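\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\Tb}{\mathcal T_{bw\star}}
\DeclareMathOperator{\dv}{div}
\begin{document}

\title{Unique ergodicity for stochastic 2D Euler equations\\ with arbitrarily weak damping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Euler equations on the two-dimensional torus, with a linear damping $\gamma$ and an additive Gaussian noise. Invariant measures in $L^\infty$ are known to exist, but uniqueness has been obtained only in strongly damped regimes. For every $\gamma>0$ we prove that the invariant measure is unique and attracts the law of every solution with bounded vorticity, under a nondegeneracy condition on the noise. The condition holds for an explicit noise for all $\gamma$ at once, and for each $\gamma$ it holds for a dense set of real analytic noises. For a generic noise, in a class allowing low spatial regularity, uniqueness holds for all $\gamma>0$.
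\end{abstract}

\noindent{\bf MSC2020}: 60H15, 37L40, 37A25, 35Q31.\\
{\bf Keywords}: Stochastic Euler equations, linear damping, invariant measures, asymptotic coupling, Lagrangian flow.

\section{Introduction}

The statistical theory of two-dimensional turbulence assumes that a randomly stirred fluid forgets its initial state. The mathematical question is whether the equations of motion have exactly one invariant measure, and whether all solutions approach it in law.

For the Navier-Stokes equations the answer is positive, even for very degenerate noise \cite{HM}. Uniqueness persists when the Laplacian is replaced by a fractional power \cite{CGHV}. In both cases the dissipation grows with the wave number, so that only finitely many directions can be unstable.

A linear friction acts equally on all scales and offers no such mechanism. The vorticity $\xi$ and the velocity $u$ then solve
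\begin{equation}\label{vor}
d\xi+u\cdot\nabla\xi\,dt+\gamma\xi\,dt=dW,\qquad u=K*\xi ,
\end{equation}
where $\gamma>0$, $K$ is the Biot-Savart kernel and $W$ is a Wiener process.

Bessaih and Ferrario \cite{BF} showed that \eqref{vor} defines a Markov semigroup on $L^\infty$ and has an invariant measure for every $\gamma>0$, when $W$ takes values in $H^s$ with $s>3$. Uniqueness and convergence were posed as a problem by Shirikyan; see \cite[Section 1.3]{KTW}. There are two recent partial answers. Bai, Feng and Zhao \cite{BFZ} prove uniqueness and exponential mixing for a bounded noise and large $\gamma$. Karlsen, Tang and Wang \cite{KTW} prove uniqueness for multiplicative noises under a strong damping-noise condition. We know of no uniqueness result for a nondegenerate additive noise and small $\gamma$.

Our main result, Theorem \ref{main}, gives uniqueness and convergence from all data in $L^\infty$, for any $\gamma>0$ and with no smallness assumption on the noise. We take a spatially homogeneous noise with Fourier amplitudes $c_k\ne0$, and require one sufficiently high dyadic shell to be forced strongly enough. This has three consequences (Corollary \ref{cor}), in which $\mathcal N$ is the Banach space of noises defined by \eqref{H0}.
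\begin{itemize}
\item If $c_k$ is comparable to $|k|^{-1}e^{-\sqrt{\log|k|}}$, the conclusion holds for all $\gamma>0$.
\item For each $\gamma>0$ it holds for a set of real analytic noises dense in $\mathcal N$.
\item For a dense $G_\delta$ subset of $\mathcal N$, the invariant measure is unique for all $\gamma>0$.
\end{itemize}
We also show that, for every noise in $\mathcal N$, invariant measures exist and are carried by $C^1$ velocity fields, and that solutions synchronize when $\gamma$ is large. We do not settle the case of an arbitrary smooth nondegenerate noise with small $\gamma$; see Remark \ref{rem}.

The proof rests on the following observation. Apart from the damping, the energy of a high frequency perturbation is multiplied by $|A\eta|^{-2}$, where $A$ is the Jacobian matrix of the Lagrangian flow and $\eta$ is a unit vector. This factor can grow exponentially. However, its average over $\eta$ equals $1$, because $\det A=1$. Hence any damping suffices if the noise randomizes $\eta$. We prove that it does by placing a very small vortex on a fluid particle. The vortex turns the tangent vectors at that particle and leaves the large scales almost unchanged.

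Several ingredients are borrowed. The description of the linearized Euler equations by a cocycle, up to a compact operator, is due to Vishik \cite{Vi}. The neutrality of the moment of order $-2$ is classical for incompressible stochastic flows \cite{BS}, and negative moments are used for passive scalars in \cite{CDG,BFP}. Comparing expectations by coupling and change of measure comes from \cite{ATW}. The control of low modes follows the asymptotic coupling method \cite{HM,GMR,KS}; see \cite{CXZZ} for compactness replacing smoothing in a mixing proof. The main new step is Proposition \ref{key}, where the negative moment is estimated although the velocity depends on the transported vorticity.

Section 2 contains the assumptions and the well posedness results. Section 3 concerns the regularity of the vorticity. The negative moment is estimated in Section 4, and it is used in Section 5 to contract small perturbations. The results on invariant measures are stated and proved in Section 6.

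\section{Preliminaries and assumptions}

\subsection{Mathematical setting}

Let $D=\mathbb R^2/2\pi\mathbb Z^2$. The spaces $L^\infty$ and $H^{-1}$ consist of functions and distributions with zero mean. We write $x^\perp=(-x_2,x_1)$ and $K*\xi=\nabla^\perp\Delta^{-1}\xi$. The $L^p(D)$ norm is $|\cdot|_p$, and $\|\xi\|=|K*\xi|_2$ is the norm of $H^{-1}$. We denote by $\mathsf P$ the Leray projection, by $\Pi_N$ the projection on the modes $|k|\le N$, and we set $Q_N=I-\Pi_N$.

Let $\mathbb Z^2_+$ contain one point of each pair $\pm k\ne0$. The noise is
\[
W(t,x)=\sum_{k\in\mathbb Z^2_+}c_k\big(\beta_k(t)\cos k\cdot x+\beta_k'(t)\sin k\cdot x\big),
\]
with independent Brownian motions for a filtration $\{\cF_t\}$. For $j\ge0$ let $\mathcal S_j=\{k\in\mathbb Z^2_+:2^j\le|k|<2^{j+1}\}$, let $W_j$ be the part of $W$ with $k\in\mathcal S_j$, and put $a_j^2=\sum_{k\in\mathcal S_j}c_k^2$. We always assume
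\begin{equation}\label{H0}
B:=\sum_{j\ge0}(1+j)^2a_j<\infty .
\end{equation}
The real sequences $c$ satisfying \eqref{H0} form a Banach space $\mathcal N$ with norm $B$. It contains all noises of the above form with values in $H^s$ for some $s>0$.

Let $0<\sigma\le\frac12$. A \emph{$\sigma$-weight} is a positive nondecreasing sequence $w=(w_j)_{j\ge0}$ such that $w_j/j^p\to\infty$ for every $p$, and $w_{j+1}\le2^\sigma w_j$ for all large $j$. Thus $w_{j+l}\le C_w2^{\sigma l}w_j$ for all $j,l\ge0$. For example, $e^{\sqrt j}$ is a $\sigma$-weight for every $\sigma$. For the main theorem we shall require
\begin{equation}\label{H1}
\sum_{i\ge0}(1+i)w_ia_i\le1
\end{equation}
and, for a single large $j$,
\begin{equation}\label{H2}
|c_k|\ge2^{-j}w_j^{-1-\sigma}\qquad\forall k\in\mathcal S_j .
\end{equation}
Since $\mathcal S_j$ has about $4^j$ points, \eqref{H2} says that the upper bound \eqref{H1} is nearly attained on one shell.

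For $h=\sum_k(h_k\cos k\cdot x+h_k'\sin k\cdot x)$ let $|h|_c^2=\sum_k(h_k^2+h_k'^2)/c_k^2$. Suppose that $h$ is adapted and that $\int|h|_c^2dt\le\epsilon^2$ a.s. By Girsanov's theorem, $W+\int_0^\cdot h$ has the law of $W$ under an equivalent measure $\mathcal E\P$, where $\log\mathcal E=-\int\langle h,dW\rangle_c-\frac12\int|h|_c^2dt$. Under $\P$, its law is within $\epsilon$ of the law of $W$ in total variation.

\subsection{The space $L^\infty$ and moduli of continuity}

As in \cite{BF}, $L^\infty$ carries the bounded weak$\star$ topology $\Tb$ and its Borel $\sigma$-algebra. On each closed ball this topology is compact and is induced by $\|\cdot\|$. A function is $\Tb$-continuous if and only if it is continuous on each ball.

For a bounded function $f$ and integers $i,\ell\ge0$ we set
\begin{gather*}
m_i(f)=\sup_{|z|\le2^{-i}}|f(\cdot+z)-f|_\infty,\qquad
\cD_\ell(f)=|f|_\infty+\sum_{i=0}^\ell m_i(f),\\
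\cD(f)=\sup_\ell\cD_\ell(f),\qquad |f|_w=|f|_\infty+\sup_iw_im_i(f).
\end{gather*}
So $\cD$ is the Dini norm, and $\cD(f)\le C_w|f|_w$. Let $\Delta_i$, $i\ge0$, be the Littlewood-Paley blocks, with frequencies in $[2^{i-1},2^{i+1}]$. If $u=K*\xi$, the operator $\Delta_i\nabla K*$ has a Schwartz kernel of zero integral at scale $2^{-i}$. Hence, for a universal constant $C_0$,
\begin{equation}\label{LP}
|\Delta_i\nabla u|_\infty\le Cm_i(\xi),\qquad
|\nabla u|_\infty\le\sum_i|\Delta_i\nabla u|_\infty\le\Lambda(\xi):=C_0\cD(\xi),
\end{equation}
and
\begin{equation}\label{scale}
|u(x)-u(y)|\le C\cD_\ell(\xi)\max(|x-y|,2^{-\ell}).
\end{equation}

A time dependent bounded vorticity gives a log-Lipschitz velocity. Its flow $X_{s,t}$, from time $s$ to time $t$, consists of measure preserving homeomorphisms. For $s\le t$, and $X=X_{s,t}$ or $X=X_{t,s}$, one has
\begin{equation}\label{hol}
|X(x)-X(y)|\le10|x-y|^\alpha,\qquad\alpha=\exp\Big(-C\int_s^t|\xi|_\infty dr\Big).
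\end{equation}
For continuous $f$ we have
\begin{align}
\cD(f\circ X)&\le C\alpha^{-1}\cD(f),\label{C1}\\
\cD_\ell(f\circ X)&\le3\cD(f)+C|f|_\infty\int_s^t\cD_\ell(\xi)\,dr,\label{C2}\\
|f\circ X|_w&\le C_w\exp\Big(\sigma\int_s^t\Lambda(\xi)\,dr\Big)|f|_w.\label{C3}
\end{align}
Indeed, \eqref{hol} gives $m_i(f\circ X)\le10m_{\lfloor\alpha i\rfloor}(f)$, whence \eqref{C1}. If $X$ maps distances at most $2^{-i}$ to distances at most $2^{n-i}$, then $m_i(f\circ X)\le m_{i-n}(f)$ for $i\ge n$, while $m_i(f\circ X)\le2|f|_\infty$ always. With Gronwall's lemma, \eqref{scale} now gives \eqref{C2}, and \eqref{LP} gives \eqref{C3}.

\subsection{Existence and uniqueness results}

We first estimate the noise along an adapted flow.

\begin{lemma}\label{chain}
Let $X_t:D\to D$ be adapted and continuous in $(t,x)$. Let $\tau\le T$ be a stopping time, and suppose that $|X_t(x)-X_t(y)|\le L|x-y|^\alpha$ for $t\le\tau$, with constants $L\ge1$ and $0<\alpha\le1$. Then $F(t,x)=\int_0^{t\wedge\tau}W(dr,X_r(x))$ has a continuous version, and for $p\ge1$
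\begin{equation}\label{Fa}
\big\|\sup_t\cD(F(t))\big\|_{L^p(\Omega)}\le CB\alpha^{-3}(1+\log L)^2\sqrt{pT}.
\end{equation}
If $\alpha=1$ and \eqref{H1} holds, then
\begin{equation}\label{Fb}
\big\|\sup_t|F(t)|_w\big\|_{L^p(\Omega)}\le C_wL^\sigma\sqrt{pT(1+\log L)}.
\end{equation}
The same bounds hold conditionally on $\cF_0$.
\end{lemma}
\begin{proof}
Let $F_j$ be the contribution of $W_j$. By the Burkholder-Davis-Gundy inequality, the $L^q(\Omega)$ norms of $\sup_t|F_j(t,x)|$ and $\sup_t|F_j(t,x)-F_j(t,y)|$ are at most $Ca_j\sqrt{qT}$ and $Ca_j\sqrt{qT}\,2^jL|x-y|^\alpha$ respectively.

Cover $D$ by $Cd^{-2}$ overlapping squares of side $d=(2^jL)^{-1/\alpha}$, and rescale each to unit size. For $q\ge8/\alpha$, Kolmogorov's chaining argument bounds the $C^{\alpha/2}$ norm on each square by $C\alpha^{-1}a_j\sqrt{qT}$ in $L^q(\Omega)$, with the supremum over $t$ included. Choose $q=p+8(1+j+\log L)/\alpha$. Taking the maximum over the squares then costs a factor $(Cd^{-2})^{1/q}\le C$. We obtain random variables $Z_j$ such that
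\begin{gather*}
|F_j(t)|_\infty\le Z_j,\qquad m_i(F_j(t))\le Z_j\min(1,2^{j-\alpha i}L)^{1/2},\\
\|Z_j\|_{L^p(\Omega)}\le C\alpha^{-3/2}a_j\sqrt{pT(1+j)(1+\log L)}.
\end{gather*}
Summation over $i$ and $j$ gives \eqref{Fa}. For \eqref{Fb}, use $w_i\min(1,2^{j-i}L)^{1/2}\le C_wL^\sigma w_j$.
\end{proof}

A solution of \eqref{vor} is an adapted, weakly$\star$ continuous $L^\infty$-valued process satisfying the equation in the sense of distributions.

\begin{theorem}\label{wp}
Let $\gamma>0$ and assume \eqref{H0}.\\
i) For each $\chi\in L^\infty$ there is a unique solution $\xi(t)=\xi(t;\chi)$ with $\xi(0)=\chi$. For $s\le t$,
\begin{equation}\label{rep}
\xi(t)=\big[e^{-\gamma(t-s)}\xi(s)+G_s(t)\big]\circ X_{t,s},
\end{equation}
where
\[
G_s(t)=F_s(t)-\gamma\int_s^te^{-\gamma(t-r)}F_s(r)\,dr,\qquad F_s(t,x)=\int_s^tW(dr,X_{s,r}(x)).
\]
If $\cD(\chi)<\infty$, then $\cD(\xi(t))$ is a.s.\ locally bounded.\\
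ii) With $C$ depending only on upper bounds for $\gamma$, $1/\gamma$ and $B$,
\begin{equation}\label{tail}
\P\Big(\sup_{t\le s\le t+1}|\xi(s)|_\infty>R\Big)\le Ce^{-R^2/C}\qquad\text{if }R\ge4e^{-\gamma t/2}|\chi|_\infty .
\end{equation}
iii) The solution, as an element of $C([0,T];H^{-1})$, depends continuously in probability on $(\chi,\gamma,c)\in(L^\infty,\|\cdot\|)\times(0,\infty)\times\mathcal N$, for $\chi$ in a ball of $L^\infty$.\\
iv) $P_t\phi(\chi)=\E\phi(\xi(t;\chi))$ is a Markov semigroup on $C_b(L^\infty,\Tb)$ and has an invariant measure. Every stationary solution satisfies \eqref{tail} for all $R$.
\end{theorem}
\begin{proof}
Suppose first that only finitely many $c_k$ are nonzero. Existence and uniqueness are then known \cite[Section 2.3]{BF}, and \eqref{rep} follows by solving the transport equation for $\xi-W$ along the flow. Formula \eqref{rep} shows that $M(t)=|\xi(t)|_\infty$ is continuous. Note also that any norm of $G_s(t)$ is at most twice the supremum over $r\le t$ of the same norm of $F_s(r)$.

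We deduce ii) from \eqref{rep}. Let $e^{-\gamma t_0}=\frac14$, $R\ge1$ and $M(0)\le R$, and stop when $M$ reaches $2R$. Divide $[0,t_0]$ into $n=\lceil Rt_0\rceil$ equal intervals $[t_l,t_{l+1}]$. On each of them \eqref{hol} holds with a universal $\alpha$. Let $Y_l$ be the supremum of $|F_{t_l}|_\infty$ on the $l$-th interval, up to the stopping time. By \eqref{Fa},
\[
\E[e^{\lambda Y_l}|\cF_{t_l}]\le2\exp(C\lambda^2B^2t_0/n)\qquad\forall\lambda>0 .
\]
Therefore $\P(\sum_lY_l>R/8)\le2^n\exp(-R^2/(CB^2t_0))\le Ce^{-R^2/C}$. Outside this event $|F_0|_\infty\le\sum_lY_l\le R/8$, so that $M(t)\le e^{-\gamma t}R+R/4$. Thus $M<2R$ on $[0,t_0]$ and $M(t_0)\le R/2$. Iterating with the levels $R,2R,4R,\dots$ gives
\[
\P(M(lt_0)>R)\le\P(M(0)>2^lR)+Ce^{-R^2/C},
\]
and \eqref{tail} follows.

Next let $\xi,\xi'$ be solutions bounded by $R$, with parameters $(\gamma,c)$ and $(\gamma',c')$ and the same Brownian motions. Put $z=K*(W'-W)$ and $v=u'-u-z$. Then
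\[
\partial_tv+\gamma(v+z)+\mathsf P\big[u'\cdot\nabla(v+z)+(v+z)\cdot\nabla u\big]=(\gamma-\gamma')u'.
\]
As long as $|W'-W|_\infty\le1$, Yudovich's argument \cite{Yu}, based on $|\nabla u|_p\le CpR$, gives
\[
\frac d{dt}|v|_2^2\le C_R|v|_2^2\log\big(e+|v|_2^{-1}\big)+C_R\big(|W'-W|_\infty+|\gamma'-\gamma|\big).
\]
Osgood's lemma yields uniqueness for all $c\in\mathcal N$. Together with \eqref{tail} and \eqref{Fa}, it also shows that the solutions driven by truncations of $c$ are Cauchy in probability in $C([0,T];H^{-1})$. Their velocities and flows converge uniformly in probability, so the limit is a solution and satisfies \eqref{rep}. Hence ii) and iii) hold in general. The last claim of i) follows from \eqref{rep}, \eqref{C1} and \eqref{Fa} by localization.

The Markov property follows from uniqueness, and the Feller property from iii). By \eqref{tail}, the Krylov-Bogoliubov argument of \cite[Section 5]{BF} applies. For a stationary solution, integrate \eqref{tail} over $\chi$ and let $t\to\infty$.
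\end{proof}

By Girsanov's theorem, the solution driven by $W+\int_0^\cdot h$ is also well defined. It satisfies \eqref{rep} with $\int_s^th(r,X_{s,r})\,dr$ added to $F_s(t)$.

\section{Regularity of the vorticity}

The equation has no smoothing effect. Nevertheless the damping makes stationary solutions regular.

\begin{theorem}\label{dini}
Let $\gamma>0$, $p\ge1$ and $B\le B_0$. Every invariant measure $\mu$ satisfies
\[
\Big(\int\Lambda(\chi)^p\mu(d\chi)\Big)^{1/p}\le C(\gamma,B_0,p)\,B .
\]
\end{theorem}
\begin{proof}
Let $\xi$ be a stationary solution on $\mathbb R$ with law $\mu$. For $n\ge0$ put
\[
M_n=\sup_{[-n-1,-n]}|\xi|_\infty,\qquad f_n=G_{-n-1}(-n)\circ X_{-n,-n-1}.
\]
By \eqref{rep} we have $|f_n|_\infty\le2M_n$ and, with uniform convergence,
\begin{equation}\label{series}
\xi(0)=\sum_{n\ge0}e^{-\gamma n}f_n\circ X_{0,-n}.
\end{equation}
By \eqref{hol}, \eqref{C1} and \eqref{Fa}, the $L^q(\Omega)$ norm of $\cD(f_n)1_{\{M_n\le R\}}$ is at most $C_qBe^{CR}$. Since $M_n$ has a Gaussian tail, $\|\cD(f_n)\|_{L^q(\Omega)}\le C_qB$ for every $q$.

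Given $\epsilon>0$, let $n_*$ be the least nonnegative integer such that $M_n\le\epsilon e^{\gamma n/2}$ for all $n\ge n_*$. In \eqref{series} we use \eqref{C1} for $n<n_*$ and \eqref{C2} for $n\ge n_*$. This gives
\[
\cD_\ell(\xi(0))\le Ce^{C\sum_{l<n_*}M_l}\sum_ne^{-\gamma n}\cD(f_n)
+C\epsilon\sum_ne^{-\gamma n/2}\int_{-n}^0\cD_\ell(\xi(s))\,ds .
\]
The $L^p(\Omega)$ norm of $\cD_\ell(\xi(s))$ is finite and independent of $s$. So the last term can be absorbed, if $\epsilon=\epsilon(\gamma)$ is small.

By \eqref{tail}, $\P(n_*=n)\le C\exp(-e^{\gamma n}/C)$. By Jensen's inequality and stationarity,
\[
\E e^{\lambda\sum_{l<n}M_l}\le\E e^{\lambda nM_0}\le Ce^{C\lambda^2n^2}.
\]
The Cauchy-Schwarz inequality and summation over $n$ show that $e^{C\sum_{l<n_*}M_l}$ has all moments. Hence $\|\cD_\ell(\xi(0))\|_{L^p(\Omega)}\le CB$, and we let $\ell\to\infty$.
\end{proof}

\begin{corollary}\label{weighted}
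Given $\gamma,B_0,\epsilon>0$, there is $\sigma_0>0$ with the following property. For $\sigma\le\sigma_0$ and each $\sigma$-weight $w$ there is $R$ such that, if $B\le B_0$ and \eqref{H1} holds, every invariant measure satisfies $\mu(|\chi|_w>R)\le2\epsilon$.
\end{corollary}
\begin{proof}
Let $\Gamma_0=C(\gamma,B_0,1)B_0/\epsilon$. By the maximal ergodic theorem, the event
\[
A=\Big\{\int_{-n}^0\Lambda(\xi(s))\,ds\le n\Gamma_0\ \text{ for all }n\ge1\Big\}
\]
has probability at least $1-\epsilon$. On $A$ the flows within $[-n-1,0]$ have Lipschitz constant at most $L_n=e^{(n+1)\Gamma_0}$. From \eqref{series}, \eqref{C3} and \eqref{Fb} we get
\[
\E\big[1_A|\xi(0)|_w\big]\le C_w\sum_ne^{-\gamma n}L_n^{2\sigma}\sqrt{1+\log L_n}.
\]
The sum is finite when $2\sigma\Gamma_0<\gamma$. Markov's inequality concludes.
\end{proof}

A solution starting from a discontinuous datum never becomes continuous, but its small scale oscillations die out.

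\begin{lemma}\label{asym}
Given $R,\epsilon>0$, there is $i_0$ such that for $|\chi|_\infty\le R$ and $t\ge i\ge i_0$
\[
\P\Big(\sup_{t\le s\le t+1}m_i(\xi(s;\chi))>\epsilon\Big)\le i^{-4}.
\]
\end{lemma}
\begin{proof}
Put $R_i=(\log i)^{2/3}$ and $l=2\gamma^{-1}\log R_i$. By \eqref{tail}, $|\xi|_\infty\le R_i$ on $[t-l,t+1]$ outside an event of probability $o(i^{-4})$. We work on the complement, where \eqref{hol} holds on this interval with $\alpha=i^{-o(1)}$.

Apply \eqref{rep} from time $t-l$. The first term is bounded by $e^{-\gamma l}R_i=1/R_i$. By \eqref{C1} and \eqref{Fa}, the supremum in time of the Dini norm of the second term has $L^5(\Omega)$ norm at most $i^{o(1)}$. Since $m_i(f)\le\cD(f)/i$, Markov's inequality gives the result.
\end{proof}

\section{Negative moments of the Lagrangian flow}

Let $\cD(\chi)<\infty$, so that the flow is $C^1$. Fix $x\in D$ and follow the particle $x_t=X_{0,t}(x)$. The process $\int_0^tW(dr,x_r+\cdot)$ is again a Wiener process with the law of $W$, because each pair $(d\beta_k,d\beta_k')$ undergoes an adapted rotation.

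In this section we write $W$ for this new process and $\xi$ for $\xi(t,x_t+\cdot)$. With the notation $\bar u=u-u(t,0)$, the equation becomes
\begin{equation}\label{frame}
d\xi+\bar u\cdot\nabla\xi\,dt+\gamma\xi\,dt=dW,\qquad u=K*\xi .
\end{equation}
Formula \eqref{rep} holds with the flow of $\bar u$. The original Jacobian matrix $A_t=DX_{0,t}(x)$ solves $\dot A_t=S_tA_t$, where $S_t=\nabla u(t,0)$. For two solutions $\xi,\xi'$ we write $v=u'-u$, $\Lambda=\Lambda(\xi(t))$ and $\Lambda'=\Lambda(\xi'(t))$.

The next lemma is a variant of an estimate of Pak and Park \cite{PP}.

\begin{lemma}\label{sup}
Let $\xi,\xi'$ solve \eqref{frame} with the same initial datum and with noises $W$ and $W+\int_0^\cdot h$. If $\Lambda$ and $\Lambda'$ are locally bounded, then
\[
|v(t)|_\infty\le C\exp\Big(C\int_0^t(\Lambda+\Lambda')\,ds\Big)\int_0^t\sum_i2^{-i}|\Delta_ih|_\infty\,ds .
\]
\end{lemma}
\begin{proof}
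We have $\partial_tv+\gamma v+\mathsf P[\bar u\cdot\nabla v+\bar v\cdot\nabla u']=K*h$. Hence $v_i=\Delta_iv$ solves
\begin{gather*}
\partial_tv_i+\bar u\cdot\nabla v_i+\gamma v_i=\Delta_iK*h+v(t,0)\cdot\nabla\Delta_iu'-\sum_lR_{il},\\
R_{il}=[\mathsf P\Delta_i,u\cdot\nabla]v_l+\mathsf P\Delta_i(v_l\cdot\nabla u').
\end{gather*}
For $|l-i|\le3$, the usual commutator estimate gives $|R_{il}|_\infty\le C(\Lambda+\Lambda')|v_l|_\infty$. For $l>i+3$, only frequencies of $u,u'$ of order $2^l$ contribute. Writing both terms in divergence form, we get $|R_{il}|_\infty\le C2^{i-l}(\Lambda+\Lambda')|v_l|_\infty$. For $l<i-3$, only frequencies of order $2^i$ contribute, and
\[
|R_{il}|_\infty\le C\Big(2^{l-i}\Lambda+\sum_{|i'-i|\le3}|\Delta_{i'}\nabla u'|_\infty\Big)|v_l|_\infty .
\]
By \eqref{LP}, $\sum_i|R_{il}|_\infty\le C(\Lambda+\Lambda')|v_l|_\infty$. Integrate along the flow of $\bar u$ and apply Gronwall's lemma to $\sum_i|v_i|_\infty$.
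\end{proof}

Taking $h=0$, we see that \eqref{frame} has pathwise uniqueness among solutions with $\Lambda$ locally bounded. We have just exhibited a weak solution in this class. By the Yamada-Watanabe theorem \cite{Ku}, the solution is a measurable nonanticipating function of the noise.

\begin{proposition}\label{key}
Let $\gamma>0$ and $\Gamma\ge2$. There is $\sigma_1(\gamma,\Gamma)>0$ such that, for $\sigma\le\sigma_1$, each $\sigma$-weight $w$ and each $R>0$, there is $j_0$ with the following property. Assume \eqref{H1}, and \eqref{H2} for some $j\ge j_0$. Set
\[
T=\frac2\gamma\log w_j,\qquad \Omega_\Gamma=\Big\{\int_0^T\Lambda(\xi(t;\chi))^2dt\le\Gamma^2T\Big\}.
\]
Then, whenever $|\chi|_w\le R$, $x\in D$ and $|\eta|=1$,
\begin{equation}\label{neg}
\E\big[1_{\Omega_\Gamma}|DX_{0,T}(x)\eta|^{-2}\big]\le e^{\gamma T}.
\end{equation}
\end{proposition}
\begin{proof}
We work with \eqref{frame}, and we put
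\[
a=\frac1{w_j}=e^{-\gamma T/2},\qquad
\kappa=\min\Big(\frac14,\Big(\frac\gamma{24\Gamma}\Big)^2\Big),\qquad
\vartheta=ae^{-\gamma\kappa T/2}.
\]
We write $f\lesssim g$ if $f\le e^{C\sigma T}g$ for all large $j$, with $C$ depending only on $\gamma$ and $\Gamma$. Constants depending on $w$ and $R$, and powers of $T$, are absorbed by this notation. It is used finitely many times, and $\sigma_1$ is chosen small accordingly.

Let $I=\lceil e^{\sigma T}\rceil$. By the definition of a $\sigma$-weight, for large $j$
\begin{equation}\label{growth}
\frac{\gamma T}{2\sigma}\le j\le I-3,\qquad\sum_{i>I}\frac1{w_i}\le e^{-\gamma T}.
\end{equation}

{\bf Step 1. The control.}
Let $E$ be a real radial Schwartz function whose Fourier transform is supported in $\{1<|k|<2\}$, with $E(0)=2$. For $y_n=y+2\pi n$, $n\in\mathbb Z^2$, and a matrix $S$, define
\[
\zeta(y)=\sum_nE(2^jy_n),\qquad \zeta_S(y)=\sum_n2^j(Sy_n)\cdot(\nabla E)(2^jy_n).
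\]
Multiplying $E$ by a factor tending to $1$, we arrange that $\zeta(0)=2$. By the symmetries of the square lattice, $\nabla K*\zeta(0)$ is then the matrix $\mathsf R:y\mapsto y^\perp$. The Fourier coefficients of $\zeta$ and $\zeta_S$ are supported in $\pm\mathcal S_j$, and are $O(4^{-j})$ and $O(4^{-j}|S|)$. Using \eqref{H2} for the first bound, we have
\begin{equation}\label{zeta}
|\zeta|_c\le Cw_j^{1+\sigma},\qquad|\zeta|_w\le C_ww_j,\qquad|\zeta|_\infty\le C .
\end{equation}
The same bounds, multiplied by $|S|$, hold for $\zeta_S$.

Let $\eta_t=A_t\eta$, and let $\theta_t$ be its continuous argument. Fix $\theta_0'$ with $|\theta_0'-\theta_0|\le\vartheta$. We construct a solution $\xi'$ of \eqref{frame} with the same initial datum and with noise $W+\int_0^\cdot h$, where
\begin{equation}\label{h}
h=(\dot b+\gamma b)\zeta+b\,\zeta_{S_t}.
\end{equation}
In \eqref{h}, $S_t$ is replaced by $0$ once $\int_0^t\Lambda^2>\Gamma^2T$. Let $\eta_t'$ solve $\dot\eta'=S_t'\eta'$, with $S'_t=\nabla u'(t,0)$, starting from the unit vector of argument $\theta_0'$. Let $\theta_t'$ be its argument and $z=\theta'-\theta$.

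The scalar function $b$ is defined recursively. Let $\delta=(64\Gamma^2T)^{-1}$ and $t_n=n\delta$, and fix $0\le\varphi\in C_c^\infty(0,1)$ with integral $1$. On $[t_n,t_{n+1}]$ we set
\[
b(t)=-\frac{z(t_n)}\delta\,\varphi\Big(\frac{t-t_n}\delta\Big)\quad\text{if }|z(t_n)|\le\vartheta,
\]
and $b=0$ otherwise. Thus $h$ is adapted and $|b|+|\dot b|\lesssim\vartheta$. By \eqref{zeta},
\begin{equation}\label{cost}
\int_0^T|h|_c^2dt\lesssim e^{-\gamma\kappa T},\qquad
\int_0^T|h|_wdt\lesssim1,\qquad \int_0^T|h|_\infty dt\le1 .
\end{equation}

{\bf Step 2. Estimates on the whole torus.}
Let $\tau$ be the first time when $\int_0^t\Lambda^2>\Gamma^2T$ or $\int_0^t\Lambda'^2>4\Gamma^2T$, with $\tau=T$ if this never happens. Up to time $\tau$ both flows have Lipschitz constant at most $e^{2\Gamma T}$. Apply \eqref{Fb} to both, with $p=T^2$. By \eqref{rep}, \eqref{C3} and \eqref{cost}, outside an event $\Omega_1$ of probability at most $2e^{-T^2}$ we have
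\begin{equation}\label{wb}
|\xi(t)|_w+|\xi'(t)|_w\lesssim1\qquad(t\le\tau).
\end{equation}
In the rest of this step and in Step 3 we argue pathwise, outside $\Omega_1$ and for $t\le\tau$.

Lemma \ref{sup} gives $|v|_\infty\le e^{C\Gamma T}2^{-j}$. Choose $C_1=C_1(\gamma,\Gamma)$ so large that $J=j-\lceil C_1T\rceil$ satisfies
\begin{equation}\label{low}
\sum_{i\le J}|\Delta_i\nabla v|_\infty\le C2^J|v|_\infty\le e^{-\gamma T}.
\end{equation}
By \eqref{growth}, $J\ge0$ for small $\sigma$. Also $1/w_J\lesssim a$, and so $\sum_{i\ge J}1/w_i\le(I+1)/w_J+e^{-\gamma T}\lesssim a$. From \eqref{LP}, \eqref{wb} and \eqref{low} we deduce
\begin{equation}\label{small}
|\nabla v|_\infty+|\xi'-\xi|_\infty+m_j(\nabla u)+\sum_{i\ge J}\big(m_i(\xi)+m_i(\xi')\big)\lesssim a .
\end{equation}
For the third term we used $m_j(\nabla u)\le C|\xi|_w\sum_i\min(1,2^{i-j})/w_i$.

Since $J\le I\lesssim1$, it follows that $\cD(\xi'-\xi)\lesssim a$, so $\Lambda'\le\Lambda+1$. Hence $\int_0^\tau\Lambda'^2<4\Gamma^2T$. Therefore $\tau=T$ on $\Omega_\Gamma\setminus\Omega_1$.

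{\bf Step 3. The velocity gradient at the particle.}
We claim that
\begin{equation}\label{claim}
|S_t'-S_t-b(t)\mathsf R|\le\vartheta .
\end{equation}
This improves on \eqref{small} by an exponential factor. Put $\rho=\xi'-\xi-b\zeta$. Then $\rho(0)=0$, $|\rho|_\infty\lesssim a$, and the matrix in \eqref{claim} is $\nabla K*\rho(t,0)$. The noise cancels in the difference of the two equations, and \eqref{h} gives
\[
\partial_t\rho+\bar u'\cdot\nabla\rho+\gamma\rho=-\bar v\cdot\nabla\xi-g,\qquad g=b\,(\bar u'\cdot\nabla\zeta-\zeta_{S_t}).
\]
Extend all fields periodically to $\mathbb R^2$. For $y\in\mathbb R^2$,
\[
|\bar u'(y)-S_ty|\le|y|\big(|\nabla v|_\infty+(1+2^j|y|)m_j(\nabla u)\big).
\]
Inserting this in the sums defining $\zeta$ and $\zeta_{S_t}$, we find $|g|_\infty\lesssim\vartheta a\le a^2$.

We have $\Delta_i\nabla K*\rho(t,0)=\int_{\mathbb R^2}\rho(t)\,\mathsf k_i$, where $\mathsf k_i=4^i\mathsf k(2^i\cdot)$ and $\mathsf k$ is a Schwartz function. Let $J<i\le I$ and $s_0=\max(0,t-\kappa T)$. For $s_0\le s\le t$, the lifted flow $X'_{s,t}$ of $\bar u'$ fixes the origin and preserves area. It is bi-Lipschitz with constant $L=e^{2\Gamma\sqrt\kappa T}$, by the Cauchy-Schwarz inequality. Testing the equation with $\psi_s=\mathsf k_i\circ X'_{s,t}$, we obtain
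\begin{multline*}
\int\rho(t)\mathsf k_i=e^{-\gamma(t-s_0)}\int\rho(s_0)\psi_{s_0}\\
+\int_{s_0}^te^{-\gamma(t-s)}\int\Big[\big(\xi(s,y)-\xi(s,0)\big)\bar v\cdot\nabla\psi_s-g\psi_s\Big]dy\,ds .
\end{multline*}
The constant $\xi(s,0)$ could be subtracted because $\bar v$ is divergence free.

The first term on the right vanishes if $s_0=0$, and is $\lesssim ae^{-\gamma\kappa T}$ otherwise. By \eqref{small},
\[
|\xi(s,y)-\xi(s,0)|\lesssim a(1+2^i|y|),\qquad|\bar v(y)|\lesssim a|y| .
\]
A change of variables gives $\int(1+2^i|y|)|y||\nabla\psi_s|\,dy\le CL^3$ and $\int|\psi_s|\le C$. So the second term is $\lesssim L^3a^2$. By the choice of $\kappa$, $L^3a\le e^{-\gamma T/4}\le e^{-\gamma\kappa T}$. Thus each block with $J<i\le I$ contributes $\lesssim ae^{-\gamma\kappa T}$, and there are at most $I\lesssim1$ such blocks.

The other blocks annihilate $\zeta$. Their total contribution is $\lesssim e^{-\gamma T}=a^2$, by \eqref{low} for $i\le J$, and by \eqref{LP}, \eqref{wb} and \eqref{growth} for $i>I$. Altogether $|\nabla K*\rho(t,0)|\lesssim ae^{-\gamma\kappa T}=\vartheta e^{-\gamma\kappa T/2}$. This proves \eqref{claim} for small $\sigma$.

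{\bf Step 4. Averaging over the initial direction.}
With $\mathsf n=(\cos\theta,\sin\theta)$ we have $\dot\theta=\mathsf n^\perp\cdot S\mathsf n$ and $\frac d{dt}\log|\eta_t|=\mathsf n\cdot S\mathsf n$. The term $b\mathsf R$ adds $b$ to the first expression and nothing to the second. On $\Omega_\Gamma\setminus\Omega_1$, \eqref{claim} therefore gives
\[
|\dot z-b|\le2\Lambda|z|+\vartheta,\qquad
\Big|\frac d{dt}\log\frac{|\eta_t'|}{|\eta_t|}\Big|\le2\Lambda|z|+\vartheta .
\]
On each time step $\int\Lambda\le\Gamma\sqrt{T\delta}=\frac18$ and $\delta\le\frac14$. Suppose $|z(t_n)|\le\vartheta$, and let $Z$ be the supremum of $|z|$ on the step. Then $Z\le\vartheta+(Z+\vartheta)/4$, so $Z\le2\vartheta$. The control cancels $z(t_n)$, whence $|z(t_{n+1})|\le(Z+\vartheta)/4\le\vartheta$. By induction $|z|\le2\vartheta$ on $[0,T]$. For large $j$ it follows that $|\eta_T'|\le e|\eta_T|$.

Let $\mathcal E$ be the Girsanov density of $h$. By \eqref{cost} and the exponential martingale inequality, $\P(\mathcal E<e^{-1})\le\exp(-e^{\gamma\kappa T/2}/8)$. Under $\mathcal E\P$ the process $\xi'$ has the law of $\xi$. Hence $\E[\mathcal E|\eta_T'|^{-2}]=\Phi(\theta_0')$, where
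\[
\Phi(\theta)=\E\,|A_T(\cos\theta,\sin\theta)|^{-2}.
\]
On $\Omega_\Gamma$ we always have $|\eta_T|^{-2}\le e^{2\Gamma T}$. Therefore, for large $j$,
\[
\E\big[1_{\Omega_\Gamma}|\eta_T|^{-2}\big]\le e^3\Phi(\theta_0')+e^{2\Gamma T}\big(\P(\Omega_1)+\P(\mathcal E<e^{-1})\big)\le e^3\Phi(\theta_0')+1 .
\]
Finally $\det A_T=1$. Computing in polar coordinates the area of $\{y:|A_Ty|\le1\}$, we get $\int_0^{2\pi}\Phi\,d\theta=2\pi$. We average the last inequality over $|\theta_0'-\theta_0|\le\vartheta$. The left side of \eqref{neg} is then at most $e^3\pi/\vartheta+1$, and $1/\vartheta\le e^{5\gamma T/8}$.
\end{proof}

\section{Contraction of small perturbations}

We return to equation \eqref{vor}. Let $\xi$ be a solution with $\Lambda$ locally bounded, and let $\xi'$ be any solution driven by $W+\int_0^\cdot h$. The difference $\rho=\xi'-\xi$, with velocity $v$, satisfies
\begin{equation}\label{diff}
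\partial_t\rho+u\cdot\nabla\rho+\gamma\rho+\mathcal C_t\rho=h-\dv(\rho v),\qquad\mathcal C_t\rho=\dv(\xi(t)\,K*\rho).
\end{equation}
The energy estimate for $v$ involves only the gradient of $u$:
\begin{equation}\label{energy}
\frac d{dt}\|\rho\|\le(\Lambda-\gamma)\|\rho\|+\|h\| .
\end{equation}

The transport operators $V_{s,t}\rho=\rho\circ X_{t,s}$ are strongly continuous on $H^{-1}$, with norm at most $\exp\int_s^t\Lambda$. The norm of $\mathcal C_t$ on $H^{-1}$ is at most $|\xi(t)|_\infty$. Hence
\[
U_{s,t}=e^{-\gamma(t-s)}V_{s,t}-\int_s^te^{-\gamma(t-r)}V_{r,t}\mathcal C_rU_{s,r}\,dr
\]
defines the evolution operators $U_{s,t}$ of the left side of \eqref{diff}.

Each $\mathcal C_r$ is compact. Indeed, for smooth $\xi$ we have $\mathcal C_r\rho=-\dv(\Delta^{-1}\rho\,\nabla^\perp\xi)$, and a continuous $\xi$ is a uniform limit of smooth functions. By dominated convergence, $U_{0,T}-e^{-\gamma T}V_{0,T}$ maps weakly null sequences to null sequences. It is therefore compact, and
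\begin{equation}\label{compact}
\lim_{N\to\infty}\big\|(U_{0,T}-e^{-\gamma T}V_{0,T})Q_N\big\|=0 .
\end{equation}
The next lemma estimates the transport part.

\begin{lemma}\label{micro}
Let $r>0$ and $L\ge1$. There is $C_{r,L}$, and for each $\rho\in H^{-1}$ there is a positive measure $\nu$ on $D\times S^1$ of mass at most $\|\rho\|^2+C_{r,L}|\Delta^{-1}\rho|_2^2$, such that
\[
\|\rho\circ X^{-1}\|\le2\Big(\int|DX(x)\eta|^{-2}\nu(dx,d\eta)\Big)^{1/2}+C_{r,L}|\Delta^{-1}\rho|_2
\]
for every $C^1$ diffeomorphism $X$ with $\det DX=1$, $|DX|\le L$, and
\begin{equation}\label{osc}
|DX(x)DX(y)^{-1}|\le2\qquad\text{for }|x-y|\le r .
\end{equation}
The measure $\nu$ does not depend on $X$.
\end{lemma}
\begin{proof}
For any vector field $Y\in L^2$, duality and a change of variables give
\[
\|(\dv Y)\circ X^{-1}\|\le|DX\,Y|_2 .
\]
Choose finitely many smooth $q_l$ with $\sum q_l^2=1$, supported in balls with centers $x_l$ and radius $r$. Let $\psi=\Delta^{-1}\rho$, $\psi_l=q_l\psi$ and $A_l=DX(x_l)$. Define $Y_l$ by its coefficients in the orthonormal Fourier basis:
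\[
\widehat Y_l(k)=\mathrm i|k|^2\widehat\psi_l(k)\frac{A_l^{-1}A_l^{-T}k}{|A_l^{-T}k|^2},\qquad k\ne0,\qquad\widehat Y_l(0)=0 .
\]
Then $\dv Y_l=\Delta\psi_l$. Since $|A_l^{-T}k|=|A_lk^\perp|$, we have $\sum_l|A_lY_l|_2^2=\int|DX(x)\eta|^{-2}d\nu$, where
\[
\nu=\sum_l\sum_{k\ne0}|k|^2|\widehat\psi_l(k)|^2\,\delta_{(x_l,\,k^\perp/|k|)} .
\]
The mass of $\nu$ is $\sum_l|\nabla\psi_l|_2^2=\|\rho\|^2+\int\psi^2\sum_l|\nabla q_l|^2$.

Put $Y=\sum q_lY_l$. The Cauchy-Schwarz inequality and \eqref{osc} give $|DX\,Y|_2^2\le4\sum_l|A_lY_l|_2^2$. Moreover
\[
\dv Y-\rho=\psi\sum_lq_l\Delta q_l+\sum_l\nabla q_l\cdot Y_l .
\]
This remainder has $H^{-1}$ norm at most $C_{r,L}|\psi|_2$, because $|\widehat Y_l(k)|\le L^2|k||\widehat\psi_l(k)|$. Composition with $X^{-1}$ multiplies that norm by at most $L$.
\end{proof}

We now remove the low modes of the perturbation by a short pulse.

\begin{proposition}\label{block}
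Let $\gamma,B_0>0$. There is $\sigma\in(0,\frac12]$, and for each $\sigma$-weight $w$ there is $j_0$, with the following property. Assume $B\le B_0$, \eqref{H1}, and \eqref{H2} for some $j\ge j_0$. Let $\mu$ be an invariant measure. Then there are $T\ge16\gamma^{-1}\log2$, $N$, $t_1\in(0,T)$, $\delta>0$ and a measurable set $\cG$ of paths on $[0,T]$ such that:\\
i) For the stationary solution with law $\mu$,
\[
\E[1_{\cG^c}\,\ell]\le\frac{\gamma T}{16},\qquad\ell:=\log2+\frac{\gamma T}4+\int_0^T\Lambda\,dt .
\]
ii) For every initial datum with $\cD(\chi)<\infty$ and every $\rho_0\in H^{-1}$,
\[
\E\big[1_\cG\|U_{0,T}Q_N\rho_0\|^2\big]\le e^{-\gamma T/2}\|\rho_0\|^2 .
\]
iii) If $\xi\in\cG$, and $\rho$ solves \eqref{diff} with $h=-t_1^{-1}1_{[0,t_1]}\Pi_N\rho(0)$ and $\sup_{[0,T]}|\rho|_\infty\le\delta$, then
\[
\|\rho(T)-U_{0,T}Q_N\rho(0)\|\le e^{-\gamma T/4}\|\rho(0)\| .
\]
\end{proposition}
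\begin{proof}
Let $\Gamma_2=C(\gamma,B_0,2)B_0$ be the bound of Theorem \ref{dini}. Define $\epsilon$ by $2\sqrt\epsilon\,(1+\gamma+\Gamma_2)=\gamma/16$, and put $\Gamma=2+\Gamma_2/\sqrt\epsilon$. Take $\sigma$ small enough for both Corollary \ref{weighted} and Proposition \ref{key}. Given $w$, the former provides $R$, and the latter provides $j_0$ and $T$. We enlarge $j_0$ so that $T\ge1$ and $e^{\gamma T/2}\ge2^8$.

For the stationary solution, $\cG_0=\Omega_\Gamma\cap\{|\xi(0)|_w\le R\}$ has probability at least $1-3\epsilon$. We obtain $\cG$ from $\cG_0$ by imposing the three conditions below, which together exclude a set of probability at most $\epsilon$. Then i) follows from the Cauchy-Schwarz inequality.

First, $X_{0,T}$ is a.s.\ $C^1$. We choose $r$ small and require \eqref{osc}. On $\cG_0$ we have $|DX_{0,T}|\le L=e^{\Gamma T}$.

Second, we choose $N\ge1+C_{r,L}$ large and require the norm in \eqref{compact} to be at most $e^{-\gamma T/2}$. Note that $|\Delta^{-1}Q_N\rho_0|_2\le\|\rho_0\|/N$. We apply Lemma \ref{micro} to $Q_N\rho_0$ and integrate \eqref{neg} against the deterministic measure $\nu$. This yields
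\[
\E\big[1_\cG\|V_{0,T}Q_N\rho_0\|^2\big]\le(16e^{\gamma T}+2)\|\rho_0\|^2 .
\]
So the left side of ii) is at most $38e^{-\gamma T}\|\rho_0\|^2$, which proves ii).

Third, in the situation of iii), Duhamel's formula shows that $\rho(T)-U_{0,T}Q_N\rho(0)$ equals
\[
\frac1{t_1}\int_0^{t_1}(U_{0,T}-U_{s,T})\Pi_N\rho(0)\,ds-\int_0^TU_{s,T}\dv(\rho v)\,ds .
\]
By \eqref{energy}, $\|\dv(\rho v)\|\le\delta\|\rho\|\le2\delta L\|\rho(0)\|$. We require
\[
\sup_{s\le t_1}\|(U_{0,T}-U_{s,T})\Pi_N\|+2\delta LT\sup_{s\le T}\|U_{s,T}\|\le e^{-\gamma T/4}.
\]
The left side tends a.s.\ to $0$ as $t_1,\delta\to0$, by strong continuity and because $\Pi_N$ has finite rank. So this condition has probability close to $1$ for small $t_1$ and $\delta$, and it implies iii).
\end{proof}

\section{Invariant measures}

We can now state the main result.

\begin{theorem}\label{main}
Let $\gamma>0$ and $B_0>0$. There is $\sigma=\sigma(\gamma,B_0)\in(0,\frac12]$, and for each $\sigma$-weight $w$ there is $j_0=j_0(\gamma,B_0,w)$, with the following property. Assume that $B\le B_0$, that $c_k\ne0$ for all $k$, that \eqref{H1} holds, and that \eqref{H2} holds for at least one $j\ge j_0$.

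Then equation \eqref{vor} has exactly one invariant measure $\mu$ on $L^\infty$. It is concentrated on Dini continuous functions, and
\begin{equation}\label{conv}
\lim_{t\to\infty}P_t\phi(\chi)=\int\phi\,d\mu\qquad\forall\chi\in L^\infty,\ \forall\phi\in C_b(L^\infty,\Tb).
\end{equation}
\end{theorem}
\begin{proof}
Let $\mu$ be an invariant measure, given by Theorem \ref{wp}. Its regularity is Theorem \ref{dini}. We use the objects of Proposition \ref{block}. Until the last step, $\phi$ is uniformly continuous on $H^{-1}$ with $|\phi|\le1$.

{\bf Step 1. A reference solution.}
Let $g_n$, $\ell_n$ and $U^n$ denote $1_\cG$, $\ell$ and $U_{0,T}$, evaluated on the path of $\xi$ in the block $[nT,(n+1)T]$. For the stationary solution, Birkhoff's theorem shows that $\ell_n/n\to0$, and that $n^{-1}\sum_{l<n}(1-g_l)\ell_l$ converges a.s. The limit has mean at most $\gamma T/16$. It is shift invariant, so by the Markov property it is a.s.\ a function of $\xi(0)$. Hence there is $\chi^*$ with $\cD(\chi^*)<\infty$ such that $\xi=\xi(\cdot;\chi^*)$ satisfies a.s.
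\begin{equation}\label{birk}
\lim_n\frac{\ell_n}n=0,\qquad\lim_n\frac1n\sum_{l<n}(1-g_l)\ell_l\le\frac{\gamma T}8 .
\end{equation}

{\bf Step 2. Stability near $\chi^*$.}
We show that, for all $R_1,\epsilon>0$, there is $d>0$ such that
\begin{equation}\label{stab}
\limsup_{t\to\infty}|P_t\phi(\chi)-P_t\phi(\chi^*)|\le12\epsilon
\end{equation}
for all $\chi$ in $\mathcal U=\{\chi:|\chi|_\infty\le R_1,\ \|\chi-\chi^*\|\le d\}$.

Let $\lambda=\gamma T/32$. Let $\xi'$ start from $\chi$ and be driven by $W+\int_0^\cdot h$. Put $\rho=\xi'-\xi$ and $\rho_n=\rho(nT)$. In the $n$-th block we take
\[
h=-t_1^{-1}1_{[nT,nT+t_1]}\Pi_N\rho_n\qquad\text{if }\|\rho_n\|\le\epsilon_1e^{-\lambda n},
\]
and $h=0$ otherwise. All $c_k$ are nonzero, so $\int_0^\infty|h|_c^2dt\le\epsilon^2$ for small $\epsilon_1$. The laws of $\xi'$ and $\xi(\cdot;\chi)$ are then within $\epsilon$ in total variation.

Apply Lemma \ref{asym} at the integer times $t$, with $i=\lfloor\sqrt t\rfloor$, and sum the probabilities. We find $n_0$, independent of $\chi$ and $d$, such that outside an event of probability $3\epsilon$
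\[
m_{\lfloor\sqrt t\rfloor}(\xi(t))+m_{\lfloor\sqrt t\rfloor}(\xi'(t))\le\delta/2\qquad\forall t\ge n_0T .
\]
Mollifying $\rho$ at scale $2^{-\lfloor\sqrt t\rfloor}$, we then get
\begin{equation}\label{interp}
|\rho(t)|_\infty\le\delta/2+C4^{\sqrt t}\|\rho(t)\|\qquad\forall t\ge n_0T .
\end{equation}

Define $Y_n=e^{-\gamma T/4}+g_n\|U^nQ_N\rho_n\|/\|\rho_n\|$, with $0/0=0$. By Proposition \ref{block} ii) and the Markov property,
\[
\E[Y_n|\cF_{nT}]\le2e^{-\gamma T/4}\le e^{-3\gamma T/16}.
\]
So $e^{3\gamma Tn/16}\prod_{l<n}Y_l$ is a positive supermartingale. It stays below $1/\epsilon$ with probability at least $1-\epsilon$. Set
\[
Z_n=\exp\Big(\sum_{l<n_0}\ell_l+\sum_{l<n}(1-g_l)\ell_l\Big)\prod_{l<n}Y_l .
\]
By \eqref{birk} there is a constant $A$, independent of $\chi$ and $d$, such that outside an event of probability $2\epsilon$
\begin{equation}\label{Z}
e^{\ell_n}Z_n\le Ae^{-\lambda n}\qquad\forall n\ge0 .
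\end{equation}

We now argue on the event where \eqref{interp} and \eqref{Z} hold. By \eqref{energy}, in every block
\begin{equation}\label{crude}
\sup_{[nT,(n+1)T]}\|\rho\|\le e^{\ell_n-\gamma T/4}\|\rho_n\|\le\min(1,Y_n)\,e^{\ell_n}\|\rho_n\| .
\end{equation}
We claim that $\|\rho_n\|\le dZ_n$ for all $n$, if $d$ is small. For $n\le n_0$ this follows from \eqref{crude}. Suppose it holds for some $n\ge n_0$. Then \eqref{Z} and \eqref{crude} give $\|\rho\|\le Ade^{-\lambda n}$ on the $n$-th block. For $d$ small, independently of $n$, the control is therefore active, and \eqref{interp} gives $|\rho|_\infty\le\delta$ on the block. If $g_n=1$, Proposition \ref{block} iii) yields $\|\rho_{n+1}\|\le Y_n\|\rho_n\|$. If $g_n=0$, we use \eqref{crude}. In both cases $\|\rho_{n+1}\|\le dZ_{n+1}$.

Thus $\|\rho(t)\|\to0$ with probability at least $1-5\epsilon$. With the total variation bound, this proves \eqref{stab}.

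{\bf Step 3. Reaching $\mathcal U$.}
Given $R$, let $R_1=2R+|\chi^*|_\infty+2$, and let $d$ and $\mathcal U$ be as in Step 2. We claim that for some $t_2>0$
\begin{equation}\label{irr}
\inf_{|\chi|_\infty\le R}\P(\xi(t_2;\chi)\in\mathcal U)>0 .
\end{equation}
Let $f$ be a Fej\'er mean of $\chi^*-\chi$, of a fixed order so large that $\|\chi^*-\chi-f\|\le d/2$ for all such $\chi$. Then $|f|_\infty\le R+|\chi^*|_\infty$, and $|f|_c$ is bounded uniformly in $\chi$.

Let $\xi'$ start from $\chi$, with the drift $h=f/t_2$. We apply \eqref{rep} and \eqref{Fa} up to the time when $|\xi'|_\infty$ reaches $R_1$. For small $t_2$ they show that $|\xi'|_\infty<R_1$ on $[0,t_2]$ with probability at least $\frac34$. On that event the equation gives
\[
\|\xi'(t_2)-\chi-f\|\le Ct_2(R_1^2+\gamma R_1)+\|W(t_2)\| .
\]
Hence $\P(\xi'(t_2)\in\mathcal U)\ge\frac12$ for small $t_2$. By the Cameron-Martin formula and the Cauchy-Schwarz inequality, $\P(\xi(t_2;\chi)\in\mathcal U)\ge\frac14\exp(-|f|_c^2/t_2)$. This is \eqref{irr}.

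{\bf Step 4. Conclusion.}
Run independent solutions from $\chi_1,\chi_2\in L^\infty$. By \eqref{tail} we can fix $R$ so that, at each sufficiently large time, both lie in the ball of radius $R$ with probability at least $1-\epsilon$. With probability at least $1-\epsilon$, this then happens at infinitely many times $nt_2$. By \eqref{irr} and the conditional Borel-Cantelli lemma, the pair enters $\mathcal U\times\mathcal U$ at one of the times $nt_2$ with probability at least $1-\epsilon$. The Markov property at the first such time, \eqref{stab} and Fatou's lemma give
\[
\limsup_{t\to\infty}|P_t\phi(\chi_1)-P_t\phi(\chi_2)|\le26\epsilon .
\]
Let $\epsilon\to0$ and integrate in $\chi_2$ with respect to $\mu$. This proves \eqref{conv} for the present $\phi$.

On any ball, a function in $C_b(L^\infty,\Tb)$ agrees with a uniformly continuous function on $H^{-1}$ having the same bound. So \eqref{tail} extends \eqref{conv} to all such functions. Integrating \eqref{conv} against another invariant measure shows that it equals $\mu$.
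\end{proof}

\begin{corollary}\label{cor}
a) Suppose that $|c_k|\,|k|\,e^{\sqrt{\log|k|}}$ is bounded above and below by positive constants. Then the conclusions of Theorem \ref{main} hold for every $\gamma>0$.\\
b) For each $\gamma>0$, the conclusions hold for a set of real analytic noises which is dense in $\mathcal N$.\\
c) There is a dense $G_\delta$ subset of $\mathcal N$ on which the invariant measure is unique for every $\gamma>0$.
\end{corollary}
\begin{proof}
a) Here $a_j$ is comparable to $e^{-\sqrt{j\log2}}$. With $\sigma=\sigma(\gamma,B)$, take
\[
w_j=\epsilon\exp\big((1-\sigma/2)\sqrt{j\log2}\big).
\]
Then \eqref{H1} holds for small $\epsilon$. Since $(1-\sigma/2)(1+\sigma)>1$, \eqref{H2} holds for all large $j$.

b) Sequences with $c_k=e^{-|k|}$ for large $k$, and $c_k>0$ or $c_k<0$ for the remaining $k$, are dense in $\mathcal N$. Fix one of them and let $B_0=B+1$. Take $w_i=\epsilon e^{\sqrt i}$, with $\epsilon$ so small that the sum in \eqref{H1} is at most $\frac12$. Increase $|c_k|$ by $2^{-j}w_j^{-1-\sigma}$ on one shell $\mathcal S_j$. This changes the sum in \eqref{H1} by $O(jw_j^{-\sigma})$, and it changes $c$ by $O(j^2w_j^{-1-\sigma})$ in $\mathcal N$. For large $j$ the new noise satisfies all the assumptions, and it is still analytic.

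c) Let $\mathrm d(\gamma,c)$ be the diameter of the set of invariant measures, in the bounded Lipschitz metric of $H^{-1}$. Suppose $(\gamma_n,c_n)\to(\gamma,c)$. By \eqref{tail}, any corresponding invariant measures are uniformly concentrated on balls of $L^\infty$, hence tight. By Theorem \ref{wp} iii), their limit points are invariant for $(\gamma,c)$. So $\mathrm d$ is upper semicontinuous, and the sets
\[
\{c\in\mathcal N:\mathrm d(\gamma,c)<1/n\ \text{ for all }\gamma\in[1/n,n]\}
\]
are open. They all contain the noises of a), which are dense in $\mathcal N$. Their intersection is the required set.
\end{proof}

\begin{remark}\label{rem}
One would like the conclusions of Theorem \ref{main} for every $\gamma>0$ and every smooth noise with all $c_k\ne0$. We have not proved this. In particular, the density in Corollary \ref{cor} b) refers to the norm of $\mathcal N$ and not to the $C^\infty$ topology.

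Assumption \eqref{H2} enters only through Proposition \ref{key}. There the vortex must dominate the error of Step 3, and this requires the forcing on one shell to be nearly as large as the oscillation of the vorticity at that scale. Another proof of \eqref{neg} for large $T$ would remove the assumption. Theorem \ref{main} also gives no rate of convergence.
\end{remark}

\subsection{Large damping}

When the damping is large, Theorem \ref{dini} suffices and no nondegeneracy is needed. The following statement is a Gaussian, pathwise counterpart of the result of \cite{BFZ}. The argument is the one used for large viscosity in \cite{Ma}.

\begin{theorem}
There is a universal constant $C_*$ such that, if $\gamma^{3/2}\ge C_*B$, the invariant measure is unique and \eqref{conv} holds. Moreover, for all $\chi_1,\chi_2\in L^\infty$,
\[
\lim_{t\to\infty}e^{\gamma t/2}\|\xi(t;\chi_1)-\xi(t;\chi_2)\|=0\qquad\P\text{-a.s.}
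\]
\end{theorem}
\begin{proof}
The process $\gamma^{-1}\xi(t/\gamma)$ solves \eqref{vor} with damping $1$ and amplitudes $\gamma^{-3/2}c_k$. For $C_*$ large, Theorem \ref{dini} gives
\[
\int\Lambda\,d\mu\le C(1,1,1)B\gamma^{-1/2}\le\gamma/4
\]
for every invariant measure $\mu$. These measures form a nonempty compact convex set, so we may choose $\mu$ ergodic. Let $\xi$ be the corresponding stationary solution. By \eqref{energy} with $h=0$ and Birkhoff's theorem, $e^{\gamma t/2}\|\xi(t;\chi)-\xi(t)\|\to0$ a.s.\ for each $\chi\in L^\infty$. Uniqueness and \eqref{conv} follow as at the end of the proof of Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ATW} M. Arnaudon, A. Thalmaier, F.-Y. Wang: Harnack inequality and heat kernel estimates on manifolds with curvature unbounded below, {\it Bull. Sci. Math.} {\bf 130} (2006), 223--233.

\bibitem{BFZ} R. Bai, C. Feng, H. Zhao: Exponential mixing for 2D stochastic damped Euler equation driven by bounded noise, arXiv:2606.29352 (2026).

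\bibitem{BS} P. H. Baxendale, D. W. Stroock: Large deviations and stochastic flows of diffeomorphisms, {\it Probab. Theory Related Fields} {\bf 80} (1988), 169--215.

\bibitem{BFP} J. Bedrossian, P. Flynn, S. Punshon-Smith: Negative regularity mixing for random volume preserving diffeomorphisms, preprint (2024).

\bibitem{BF} H. Bessaih, B. Ferrario: Invariant measures for stochastic damped 2D Euler equations, {\it Comm. Math. Phys.} {\bf 377} (2020), 531--549; arXiv:1909.00424.

\bibitem{CXZZ} Y. Chen, S. Xiang, Z. Zhang, J.-C. Zhao: Exponential mixing for the randomly forced NLS equation, arXiv:2506.10318 (2025).

\bibitem{CGHV} P. Constantin, N. Glatt-Holtz, V. Vicol: Unique ergodicity for fractionally dissipated, stochastically forced 2D Euler equations, {\it Comm. Math. Phys.} {\bf 330} (2014), 819--857.

\bibitem{CDG} M. Coti Zelati, T. D. Drivas, R. S. Gvalani: Mixing by statistically self-similar Gaussian random fields, {\it J. Stat. Phys.} {\bf 191} (2024).

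\bibitem{GMR} N. Glatt-Holtz, J. C. Mattingly, G. Richards: On unique ergodicity in nonlinear stochastic partial differential equations, {\it J. Stat. Phys.} {\bf 166} (2017), 618--649.

\bibitem{HM} M. Hairer, J. C. Mattingly: Ergodicity of the 2D Navier-Stokes equations with degenerate stochastic forcing, {\it Ann. of Math.} {\bf 164} (2006), 993--1032.

\bibitem{KTW} K. H. Karlsen, H. Tang, F.-Y. Wang: Stochastic Euler equations with pseudo-differential noise: continuous and discontinuous perturbations in compressible and incompressible flows, arXiv:2605.16963 (2026).

\bibitem{KS} A. Kulik, M. Scheutzow: Generalized couplings and convergence of transition probabilities, {\it Probab. Theory Related Fields} {\bf 171} (2018), 333--376.

\bibitem{Ku} T. G. Kurtz: The Yamada-Watanabe-Engelbert theorem for general stochastic equations and inequalities, {\it Electron. J. Probab.} {\bf 12} (2007), 951--965.

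\bibitem{Ma} J. C. Mattingly: Ergodicity of 2D Navier-Stokes equations with random forcing and large viscosity, {\it Comm. Math. Phys.} {\bf 206} (1999), 273--288.

\bibitem{PP} H. C. Pak, Y. J. Park: Existence of solution for the Euler equations in a critical Besov space $B^1_{\infty,1}(\mathbb R^n)$, {\it Comm. Partial Differential Equations} {\bf 29} (2004), 1149--1166.

\bibitem{Vi} M. Vishik: Spectrum of small oscillations of an ideal fluid and Lyapunov exponents, {\it J. Math. Pures Appl.} {\bf 75} (1996), 531--557.

\bibitem{Yu} V. I. Yudovich: Non-stationary flows of an ideal incompressible fluid, {\it U.S.S.R. Comput. Math. and Math. Phys.} {\bf 3} (1963), 1407--1456.

\end{thebibliography}
\end{document}
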